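# Homology balls and the four-ball genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a knot in $S^3$ that bounds a smooth surface of genus $52$ in an integer homology four-ball, but bounds no surface of that genus in $B^4$, even a locally flat one. Consequently no lower bound that holds in all homology balls, as $\tau$ and the signatures do, can determine the four-ball genus. The obstruction comes from families of orthogonal representations of the surface group.

## 1 Introduction

By a *homology ball* we mean a compact oriented four-manifold with boundary $S^3$ and the integral homology of a point. A knot $K\subset S^3$ bounds oriented surfaces in every homology ball. Let $g^*(K)$ be the least genus of a smooth such surface in $B^4$, and $g^*_{\rm top}(K)$ the least genus of a locally flat one.

Ozsváth and Szabó [OS] proved that $|\tau(K)|\le g^*(K)$, and their inequality holds equally in every smooth homology ball. So do its refinement by Hom and Wu [HW], the classical signature bound [KT], and the bounds from Casson–Gordon and $L^2$-signatures [Gi, Ch]. This could be a limitation of the methods, or it could be that the minimal genus is the same in all homology balls. We show that it is a limitation.

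**Theorem 1.1.** *There is a knot $K\subset S^3$ with the following properties.*

1. *$K$ bounds a smooth surface of genus $52$ in a smooth homology ball whose fundamental group is the binary icosahedral group.*
2. *If $K$ bounds a locally flat surface of genus at most $52$ in a topological homology ball $X'$, then there is a nontrivial homomorphism $\pi_1(X')\to SO(3)$.*

Taking $X'=B^4$ gives:

**Corollary 1.2.** *This knot has $g^*(K)\ge g^*_{\rm top}(K)\ge 53$. Every knot invariant that bounds the genus from below in all smooth homology balls is at most $52$ on $K$.*

To our knowledge this is the first knot in $S^3$ whose genus is shown to drop in an integer homology ball, in either category. The analogue for rational homology balls is well known: the figure-eight knot is slice in one [Ka]. For knots in other homology spheres the answer can depend on the filling [Ak]; see also [KR] for related questions. The closest precedent in spirit is Taubes's theorem [Ta] that the sum of the Poincaré sphere and its mirror, which bounds an acyclic manifold, bounds no smooth contractible one.

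Here is the idea. The homology ball is built from a presentation $\langle\gamma_1,\gamma_2\mid r_1,r_2\rangle$ of the binary icosahedral group. In the complement of our surface the relations become $r_j(\gamma)=u_j$, with $u_j$ a product of meridians. We find an irreducible family of $O(5)$-representations of this complement that passes twice through a single dihedral representation of the knot group. The $\gamma_i$ are trivial at the first passage and icosahedral at the second.

Now take a competing surface of genus $52$. Its double branched cover is definite, and this forces the family to extend over its complement near the first passage. A parity argument carries the extension to the second passage. If $\pi_1(X')$ has no nontrivial $SO(3)$-representation, the extension there yields a finite solvable quotient that violates a Casson–Gordon bound.

Section 2 collects the facts we need about branched covers. The knot is constructed in Section 3, and Theorem 1.1 is proved in Section 4. Section 5 records what remains open.

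**Remarks.** Several ingredients are borrowed. Constraining a surface by tying in knots of large signature goes back to [CG, Gi, COT]. Flat connections are extended over definite manifolds by gauge theory in [Ta, Da, ADHLP]. Our finite-dimensional substitute discards the positive part of an isotropic obstruction, as in [BJ]. Solving group equations by a degree argument is due to Gerstenhaber and Rothaus [GR], and the parity argument is modeled on the fixed point theorems of Kollár and Szabó [KS].

## 2 Properties of double branched covers

Let $S$ be a connected, oriented, locally flat surface of genus $g$ in a homology ball $X$, with boundary a knot $K$. Its exterior $W$ has $H_1(W)=\mathbb Z$ and $H_2(W)=\mathbb Z^{2g}$, with zero intersection form. Let $\Pi$ and $\pi_K$ be the quotients of $\pi_1(W)$ and of the knot group by the square of a meridian $\mu$.

Let $Y$ be the double cover of $X$ branched along $S$, and let $M=\partial Y$. Then $\pi_1(Y)$ has index two in $\Pi$. The group $H_1(Y)$ has odd order, and the covering involution acts by $-1$ on it and on $H_2(Y;\mathbb Q)$. Moreover $b_3(Y)=0$, $b_2(Y)=2g$ and $\sigma(Y)=\sigma(K)$; see [KT].

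A compact topological four-manifold becomes smoothable after connected sum with a closed simply connected one [FQ]. This lets us use differential forms and the signature theorem of [APS] in the topological category.

### 2.1 Dihedral representations

A character $\chi\colon H_1(Y)\to S^1$ determines a representation $\rho_\chi\colon\Pi\to O(2)$ that sends $\mu$ to a fixed reflection. Every representation with this value on $\mu$ arises so.

Write $h_i=\dim H_i(Y;\chi)$. Let $b^+$ and $\sigma_\chi$ be the positive index and the signature of the twisted intersection form, and put
$$I(Y,\chi)=h_2-b^+-h_3 .$$

**Lemma 2.1.** *If $\chi|_M$ is nontrivial, then $I(Y,\chi)$ depends only on $K$, $g$ and $\chi|_M$.*

*Proof.* Let $d=\dim H^1(M;\chi)$, and let $\ell$ be the rank of $H^1(Y;\chi)\to H^1(M;\chi)$. By duality $h_1=h_3+\ell$, and the radical of the form has dimension $d-\ell$. The Euler characteristic is $1+2g=h_2-2h_3-\ell$. Hence $2I=1+2g-\sigma_\chi+d$. Finally, $\sigma_\chi-\sigma(Y)$ depends only on $(M,\chi|_M)$ by [APS]. ∎

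### 2.2 Bands

Attaching a band to a smooth surface, in a collar of $\partial X$, attaches a two-handle to $Y$. Inserting $N$ full twists in the band changes the framing by $\pm2N$. We call the twists *positive* if they raise it.

Suppose $\chi$, possibly trivial, extends over the handle. Then $h_3$ is unchanged and $h_2$ grows by at most one. If $h_2$ grows, enough positive twisting makes $b^+$ grow too. Thus:

**Lemma 2.2.** *Attaching a band with sufficiently many positive twists does not increase $I(Y,\chi)$.* ∎

A *half-disk* is an embedded disk $\Delta\subset X$ that meets $S\cup\partial X$ exactly in its boundary, which consists of an arc in $S$ and an arc in $\partial X$. Deleting a neighborhood of $\Delta$ exhibits $S$ as a smaller surface in a copy of $X$ with a band attached. The preimage $\tilde\Delta\subset Y$ is the cocore of the corresponding handle. Inserting $N$ positive twists in this band leaves $X$, $\Pi$ and the homology of $Y$ unchanged, and changes the intersection form by
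$$x\cdot x\ \longmapsto\ x\cdot x+2N\,|x\cdot\tilde\Delta|^2. \tag{1}$$

### 2.3 Twisted Betti numbers

For an orthogonal representation $\alpha$ of $\Pi$ and $t\in S^1$, let $\alpha_t$ be its tensor product with the character $\mu\mapsto t$ of $\pi_1(W)$. Call $\alpha$ *small* if
$$\dim H_2(W;\alpha_t)\le 2g\dim\alpha$$
for some $t$, and hence for all but finitely many $t$. By semicontinuity this is an open condition on $\alpha$.

**Lemma 2.3** (compare [CG])**.** *If $\alpha(\pi_1Y)$ is a finite $3$-group, then $\alpha$ is small.*

*Proof.* Realize $\alpha\otimes\mathbb C$ over a discrete valuation ring whose residue field $\mathbb F$ has characteristic $3$. A normal $3$-subgroup acts trivially on simple modules over $\mathbb F$, so the composition factors of the reduction are the characters $\mu\mapsto\pm1$. Twist each by an indeterminate $t$. Specializing to $t=\pm1$ shows that its second Betti number over $\mathbb F(t)$ is at most $2g$. Betti numbers are subadditive in the coefficients and can only grow under reduction. ∎

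### 2.4 Obstructions to deformation

Choose a surjection $\pi_K*F_m\to\Pi$ extending the natural map, with $F_m$ free of rank $m$. Let $\mathcal N$ be its kernel. For an orthogonal $\Pi$-module $V$, put
$$Z(V)=\operatorname{Hom}_\Pi(\mathcal N,V),\qquad \mathcal H^i(V)=H^i(Y,M;V)^{\mathbb Z/2}.$$
The map $H^i(\Pi,\pi_K;V)\to\mathcal H^i(V)$ is bijective for $i=1$ and injective for $i=2$. The five-term sequence, taken relative to $\pi_K$, therefore gives an exact sequence
$$0\to\mathcal H^1(V)\to V^m\to Z(V)\to\mathcal H^2(V). \tag{2}$$
The middle map is the derivative of the relations with respect to the free generators. For $o\in Z(V)$, let $o^2\in\mathbb R$ be the cup square of its image in $\mathcal H^2(V)$.

Let $\rho$ be a representation of $\pi_K*F_m$ in $O(5,\mathbb R[[z]])$ that is trivial on $\mathcal N$ modulo $z^j$, where $j\ge1$. The coefficient of $z^j$ in $\rho|_{\mathcal N}$ is an element $o\in Z(\mathfrak{so}(5))$.

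**Lemma 2.4.** $o^2=0$.

*Proof.* We may assume $Y$ smooth. Take a good cover and a Čech cocycle with values in $\pi_1(Y)$ defining the universal cover. Lift it to a cochain in $\pi_K*F_m$ that is a cocycle near $M$, and apply $\rho$. The resulting constant transition functions satisfy the cocycle condition modulo $z^j$, and the leading error is a Čech representative of the class of $o$.

Using a partition of unity, correct them by terms of order at least $z^j$, supported away from $M$, to a smooth cocycle. Give the resulting formal family of bundles a connection $A$ whose local forms are $O(z^j)$ and vanish near $M$. Its curvature is $F=z^j\omega+\cdots$. By the Čech–de Rham correspondence, $\omega$ represents the class of $\pm o$.

A formal family of smooth bundles is isomorphic to a constant family, so
$$\frac{d}{dz}\int_Y\operatorname{tr}F\wedge F=2\int_M\operatorname{tr}\dot A\wedge F=0.$$
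The coefficient of $z^{2j}$ in $\int_Y\operatorname{tr}F\wedge F$ is a nonzero multiple of $o^2$. ∎

## 3 Construction of the knot

The binary icosahedral group $Q\subset SU(2)$ has generators $\gamma_1,\gamma_2$ and relators
$$r_1=\gamma_1^{-2}\gamma_2\gamma_1\gamma_2,\qquad r_2=\gamma_2^{-4}\gamma_1\gamma_2\gamma_1 .$$
These have twelve letters in all, and their exponent matrix is unimodular.

Let $k=\mathbb Q(\sqrt3,\sqrt5)\subset\mathbb R$. The image of $Q$ in $SO(3)$ can be taken to have entries in $k$.

### 3.1 A variety with two special arcs

Write $\mathbb R^5=\mathbb Re_0\oplus\mathbb Re_1\oplus\mathbb R^3$, and let $\mathbb S$ be the unit sphere in $e_0^\perp$. Let $R_0$ be the reflection with normal $e_0$. For $p\in\mathbb S$, let $R(p)$ be the reflection with normal $\frac12e_0+\frac{\sqrt3}2p$, so that $(R_0R(p))^3=1$.

Let $\iota=\operatorname{diag}(1,1,-1,-1,-1)$. It acts on $\mathbb S$, and on matrices by conjugation. It centralizes the subgroup $SO(3)$ acting on the last summand.

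Let $u_1,u_2$ be words of even length in letters $x_a$, $a\in P$, such that each letter occurs exactly once in $u_1u_2$. Write $u_j(p)$ for the result of substituting $x_a=R(p_a)$. Consider the $k$-variety of tuples
$$v=\big((p_a)_{a\in P},\ (p_{j,\nu})_{1\le j\le2,\ 1\le\nu\le4},\ G_1,G_2\big)\in\mathbb S^P\times\mathbb S^8\times SO(3)^2$$
satisfying
$$u_j(p)=r_j(G_1,G_2),\qquad j=1,2. \tag{3}$$

**Lemma 3.1.** *For suitable $u_1,u_2$, this variety has an $\iota$-invariant irreducible component $\mathcal V$ containing two convergent arcs $v_0(s),v_1(s)\in\mathcal V(k[[s]])$ with the following properties.*

1. *Each arc is Zariski dense in $\mathcal V$, and $v_i(-s)=\iota v_i(s)$.*
2. *On each arc every sphere coordinate has the form $e_1+s\xi+O(s^2)$, with $\xi\in\mathbb R^3$. For each $j$ the four vectors $\xi_{j,\nu}$ are affinely independent. Among the differences $\xi_a-\xi_b$, $a,b\in P$, there are four of which any three are linearly independent.*
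3. *$G_1=G_2=1$ at $v_0(0)$, while $G_1\ne1$ at $v_1(0)$.*

*Proof.* The products $R(p)R(p')$ form an irreducible family containing $1$. The connected group they generate is normalized by the stabilizer $SO(4)$ of $e_0$ and is not contained in it, so it is $SO(5)$. Hence for some even $d\ge6$ the map
$$w(\mathbf a)=R(a_1)\cdots R(a_d),\qquad w\colon\mathbb S^d\to SO(5),$$
is a submersion at some rational point $\mathbf a^0$.

Choose a path in $SU(2)^2$ from $(1,1)$ to the generators of $Q$, and let $G(t)$ be its image in $SO(3)^2$. The loops $r_j(G(t))$ are null-homotopic. Each is therefore a pointwise product of based loops $\lambda_{j,1},\dots,\lambda_{j,c}$ lying in any prescribed neighborhood of $1$. Set
$$u_j=\prod_{i=1}^c w(\mathbf a_{j,i})\,w(\mathbf b_{j,i})^{-1},$$
with independent variables.

Put $\mathbf b_{j,i}=\mathbf a^0$, and solve $w(\mathbf a_{j,i}(t))=\lambda_{j,i}(t)w(\mathbf a^0)$ using a local section of $w$ through $\mathbf a^0$. This gives a path of solutions of (3) along which the equations are submersive. It lies in a single component $\mathcal V$.

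Let $\mathcal D\subset\mathbb S^P\times\mathbb S^8$ be the irreducible locus on which all the tuples $\mathbf a_{j,i},\mathbf b_{j,i}$ coincide. Both $\mathcal D\times\{G(0)\}$ and $\mathcal D\times\{G(1)\}$ solve (3), and each contains an endpoint of our path. So both lie in $\mathcal V$, and $\mathcal V$ is $\iota$-invariant. In each of these loci take the arc whose sphere coordinates are
$$\frac{(4-s^2|\xi|^2)\,e_1+4s\,\xi}{4+s^2|\xi|^2},$$
with generic rational $\xi$'s. These arcs have every required property except density, and the equations are submersive along them for small $s\ne0$.

Choose $\dim\mathcal V$ ambient coordinates that are étale along the punctured arc. Add to them convergent series over $k$ that have the correct parity, vanish to high order, and are algebraically independent over $k(s)$. Hensel's lemma determines the remaining coordinates uniquely near the old ones. The new arc is convergent, lies in $\mathcal V$, and is dense there. It is symmetric by uniqueness. ∎

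### 3.2 The homology ball

Let $A_i$ consist of the pairs $(l,\nu)$, where $l$ is an occurrence of $\gamma_i^{\pm1}$ in a relator and $\nu\in\{0,\dots,4\}$, together with the elements of $P$ if $i=1$. We call $\nu$ the *lane*. An index is *active* unless it is in lane $0$. There are $n=60+|P|$ indices, of which $48+|P|$ are active.

Let $J_i\subset B^3$ be a connected sum of trefoils, one for each $a\in A_i$. Modulo squares of meridians, its group is generated by meridians $\mu$ and $x_a$, subject to $(\mu x_a)^3=1$. Pull fingers of $J_i$ toward the base point. This gives a ball $b_i$ around the base point and disjoint disks $\delta_l\subset\partial b_i$, such that $J_i\cap b_i$ consists of five arcs in each $\delta_l$, with meridians $x_{l,0},\dots,x_{l,4}$.

In $B^4\#2(S^1\times S^3)$ take two disjoint copies of $B^3\times[0,1]$ with ends on the boundary, the $i$-th running once over the $i$-th summand. They contain the annuli $J_i\times[0,1]$. Join the four balls $b_i\times\{0,1\}$ by tubes to form one ball $B_0\subset S^3$, which serves as base point. In a collar, attach three bands that miss $B_0$, form the connected sum of the four boundary knots, and identify the four meridians $\mu$.

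We obtain a surface $S_1$ of genus two with boundary
$$K_1=J_1\#-J_1\#J_2\#-J_2 .$$
The group $\pi_{K_1}$ has generators $\mu$, $x_a$ from the ends at $0$, and $x'_a$ from the ends at $1$. In the complement of $S_1$ we have $x_a'=\gamma_ix_a\gamma_i^{-1}$ for $a\in A_i$, where $\gamma_i$ runs through $b_i\times[0,1]$.

For a letter $l$ equal to $\gamma_i$, call the end at $0$ its *entrance* and the end at $1$ its *exit*. For $\gamma_i^{-1}$ do the opposite. This defines entrance and exit copies of $\delta_l$, and meridians $x^{\rm in}_{l,\nu}$ and $x^{\rm out}_{l,\nu}$.

Read each relator from right to left. Whenever $l^+$ follows $l$, join the exit disk of $l$ to the entrance disk of $l^+$ by a *corridor* $D^2\times[0,1]\subset B_0$. Choose the ten corridors disjoint. Join the last exit disk of $r_j$ to its first entrance disk by an arc $\beta_j\subset S^3-K_1$ that misses the corridors and represents $u_j^{-1}$.

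Let $\alpha_j$ be the arc that runs through the sets $b_i\times[0,1]$ alongside the $\delta_l\times[0,1]$, and just beneath the corridors, in the order given by $r_j$. Perform surgery on interior push-offs of the two circles $\alpha_j\cup\beta_j$. The result $X$ has fundamental group $Q$ and Euler characteristic one, so it is a homology ball. The group of $S_1\subset X$ is
$$\Pi_1=\big\langle \mu,x_a,\gamma_i\ \big|\ \mu^2,\ x_a^2,\ (\mu x_a)^3,\ [\gamma_i,\mu],\ r_j=u_j\big\rangle .$$

The circle $\alpha_j\cup\beta_j$ bounds a disk $\Delta_j$ missing $S_1$, made of a thin annulus and a surgery disk $D^2\times\{\rm pt\}$. The belt sphere $\Sigma_j=\{0\}\times S^2$ meets it once. Replacing the surgery disk by the graph of a map $D^2\to S^2$, we can add any multiple of $[\Sigma_j]$ to $[\Delta_j]$ while keeping $\Delta_j$ embedded.

### 3.3 Making the branched cover definite

In each corridor attach five parallel oriented bands $b$, joining arcs in the same lane. Farther out in the collar attach the dual band $b'$ of each, which undoes it. Insert full twists in both $b$ and $b'$. The boundary is still a knot, and the new surface $S_2$ has genus $2+50=52$. The bands impose the relations
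$$x^{\rm out}_{l,\nu}=x^{\rm in}_{l^+,\nu}. \tag{4}$$

For each $j$, the sets $\delta_l\times[0,1]$ and the corridors fit together into an embedded $D^2\times[0,1]$, whose ends we extend through the collar. It contains five parallel arcs on $S_2$, one in each lane, running along the annuli and the cores of the bands $b$. It has a one-sided collar missing $S_2$, directed into the $b_i\times[0,1]$ and inward from the corridors. We take $\alpha_j$ to be the core of the far face of this collar.

Five parallel copies of $\Delta_j$, extended across the collar, now give disjoint half-disks $\Delta_{j,0},\dots,\Delta_{j,4}$ for $S_2$. Call the corresponding ten bands the *closing bands*. A representation kills their meridians exactly when it satisfies
$$x^{\rm out}_{{\rm last},\nu}=u_j\,x^{\rm in}_{{\rm first},\nu}\,u_j^{-1}. \tag{5}$$
Twist the closing bands too, obtaining $S_3\subset X$ with boundary $K_3$.

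Every number of full twists will be a multiple of three. The knot $K_3$ comes from $K_1$ by twisting along the meridians of the bands, and this has two consequences.

* The Fox $3$-colorings of $K_3$ correspond to those of $K_1$.
* Every representation of $\pi_{K_1}$ satisfying (4) and (5) induces one of $\pi_{K_3}$.

We use representations that send $\mu$ and the meridians of lane $0$ to $R_0$, and send the active $x_a,x'_a$ to $R(p_a),R(p'_a)$. Taking all $p_a=p'_a=e_1$ gives a dihedral representation, that is, a character $\chi_0$ of order three on the branched cover of the knot. It extends over all our surfaces, with $\gamma_i\mapsto1$. Put
$$D=40+|P|.$$

**Proposition 3.2.** *The twists can be chosen so that the branched cover $Y_3$ of $S_3$ is positive definite and $I(Y_3,\chi_0)\le D$.*

*Proof.* Let $Y_i$ be the cover of $S_i$. Since $\sigma(K_1)=0$, we have $I(Y_1,1)=2$.

Next we compute $h_1=\dim H^1(\Pi_1;\mathbb R^2)$ for $\chi_0$. Normalize cocycles to vanish on $\mu$, which leaves one dimension of coboundaries. Each active $x_a$ contributes one parameter, and the others contribute none. The values on the $\gamma_i$ are determined by the relations $r_j=u_j$. The relations $[\gamma_i,\mu]$ then say that the values on $u_1$ and $u_2$ are fixed by $\mu$. These are two independent conditions, since each letter of $P$ occurs once. So $h_1=45+|P|$. The Euler characteristic of $Y_1$ is five, and therefore
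$$I(Y_1,\chi_0)\le h_2-h_3=50+|P|.$$
By Lemma 2.2 we can twist the bands $b,b'$, one after another, so that both bounds hold for $Y_2$.

Let $d_j\in H_2(Y_2;\mathbb Q)$ be the class of $\tilde\Delta_{j,0}$. The lifts of the $\Sigma_j$ span an isotropic subspace, and a lift of $\Sigma_j$ meets $d_i$ in $\pm\delta_{ij}$. Adding $c[\Sigma_j]$ to $[\Delta_j]$ thus changes $d_j\cdot d_j$ by $\pm4c$ and fixes $d_1\cdot d_2$. So we may assume that $d_1,d_2$ span a negative definite plane. Its orthogonal complement is positive definite, because $I(Y_2,1)\le2$. By (1), enough positive twisting of the closing bands makes $Y_3$ positive definite.

Finally, the classes in $H^1(\partial Y_2;\chi_0)$ take arbitrary values on the ten curves $\partial\tilde\Delta_{j,\nu}$. To see this, differentiate our representations subject to (4) alone. Varying the last exit vector of an active lane violates only that lane's relation (5). Varying the last letter of $u_j$ moves $u_je_0$ to first order, and so violates (5) in lane $0$ of $r_j$.

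Hence the radical of the twisted form contains a subspace that maps isomorphically to $\mathbb C^{10}$ under intersection with the $\tilde\Delta_{j,\nu}$. By (1), its sum with a maximal positive subspace becomes positive after twisting. So $I(Y_3,\chi_0)\le40+|P|$. ∎

### 3.4 Test curves

We use two kinds of unknotted curves in $S^3-K_3$.

* *Single curves* are the meridians of the bands $b'$ and of the closing bands. They have linking number zero with $K_3$, and they represent the relations (4) and (5).
* For distinct $x,y\in\{\mu\}\cup\{x_a:a\in A_i\}$, take a thin disk in $B^3$ that meets $J_i$ twice with the same sign and whose boundary represents $xy$. Its copies at the two ends give a *pair* of curves $c,c'$, representing $xy$ and $x'y'$ (with $\mu'=\mu$).

The thin disks are neighborhoods of arcs. We may take them disjoint from each other, and from $B_0$, the bands and the $\beta_j$.

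Number the single curves and the pairs by an index $q$. For a single curve, tie a sum of $N_q$ right-handed trefoils into its band, with zero framing. For a pair, tie that sum into the two strands through the disk at every level of $B^3\times[0,1]$. On the boundary this infects $c$ and $c'$ by mirror image knots. The result is our surface $S\subset X$, and $K=\partial S$.

In the branched cover these operations tie local knots in attaching circles, or replace solid tori by knot exteriors. The Alexander polynomial of the trefoil is nonzero at cube roots of unity. So the homology and intersection forms, untwisted or twisted by $\chi_0$, are unchanged, as are the $3$-colorings. In particular Proposition 3.2 holds for $S$, and $\sigma(K)=104$. There is also the usual surjection $\pi_K\to\pi_{K_3}$.

**Proposition 3.3.** *The $N_q$ can be chosen so that the following holds for every surface of genus $52$ bounded by $K$ in any homology ball.*

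1. *Consider a finite quotient of $\Pi$ in which $\pi_1(Y)$ has image a $3$-group, and whose restriction to $\pi_K$ factors through $\pi_{K_3}$. It kills every single curve, and it kills either both or neither of the curves in each pair.*
2. *Let $\alpha\colon\Pi\to O(5)$ be small. Suppose that its restriction to $\pi_K$ is of the form in Section 3.3, satisfies (4) and (5), and has all $p_a,p'_a$ near $e_1$. Then $|p_a-p_b|=|p'_a-p'_b|$ for all active $a,b\in A_i$.*

*Proof.* Let $N$ be the closed three-manifold obtained by gluing $S\times S^1$ to the exterior of $K_3$. The estimate of Cheeger and Gromov [ChG], applied to flat unitary bundles, gives a constant $C$ such that the Atiyah–Patodi–Singer invariant satisfies $|\rho(N,\alpha)|\le C\dim\alpha$ for all unitary $\alpha$. Choose the $N_q$ so that
$$\tfrac25N_q>C+104+2\sum_{q'<q}N_{q'} .$$

In case 1 let $\alpha$ be the regular representation of the quotient, which is small by Lemma 2.3. For a curve $c$, let $\Theta(c)$ be the average, over the eigenvalues of $\alpha_t(c)$, of the signature function of the trefoil. That function is $0$ for $|\arg|<\pi/3$ and $-2$ for $|\arg|>\pi/3$. Put $\theta_q=\Theta(c)$ for a single curve, and $\theta_q=\Theta(c)-\Theta(c')$ for a pair.

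The manifold $\partial W$ is obtained from $N$ by infection. For generic $t$, the standard infection cobordism (as in [COT]) gives
$$\rho(\partial W,\alpha_t)=\rho(N,\alpha_t)+\dim\alpha\sum_q\pm N_q\theta_q .$$
By [APS] and smallness, the left side has absolute value at most $104\dim\alpha$.

In case 1, a curve with nontrivial image has $\Theta=-\frac43$, and one with trivial image has $\Theta\in\{0,-2\}$. In case 2, $\theta_q\in\frac25\mathbb Z$. In both cases a nonzero $\theta_q$ satisfies $\frac25\le|\theta_q|\le2$. Considering the largest $q$ with $\theta_q\neq0$, we conclude that all $\theta_q$ vanish. This proves 1.

In case 2, the eigenvalues of $R(p_a)R(p_b)$ are $e^{\pm2i\phi},1,1,1$, where $\phi$ is the small angle between the normals. The jumps of $\Theta$ as a function of $t$ determine $\phi$, and hence $|p_a-p_b|$. ∎

## 4 Proof of Theorem 1.1

Part 1 has been established. For part 2, suppose that $K$ bounds a surface of genus at most $52$ in $X'$, and that every homomorphism $\pi_1(X')\to SO(3)$ is trivial. From now on $W$, $Y$ and $\Pi$ refer to this surface. Since $\sigma(K)=104$, its genus is $52$ and $Y$ is positive definite.

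We first determine which colorings extend. We then constrain analytic families of representations, produce such families from a square system of equations, and reach a contradiction by counting solutions modulo two.

### 4.1 Colorings

Identify $\operatorname{Hom}(H_1M,\mathbb Z/3)$ with the space of colors $(c_a,c'_a)\in\mathbb F_3^{2n}$, where $\mu$ has color zero. Let $E$ be the subspace of characters that extend to $H_1(Y)\to S^1$.

**Lemma 4.1.** *$E$ contains $\chi_0$. Every element of $E$ satisfies $c'_a=c_a$ for all $a$.*

*Proof.* We first bound $\dim E$ as in [Gi]. Let $B$ be the image of $H_1(M)$ in $H_1(Y)$, so that $E=\operatorname{Hom}(B,\mathbb Z/3)$. The kernel of $H_1(M)\to B$ is the image of
$$H_2(Y,M)\cong\mathbb Z^{104}\oplus\operatorname{Hom}(H_1Y,\mathbb Q/\mathbb Z),$$
and the second summand has image $\operatorname{Hom}(B,\mathbb Q/\mathbb Z)$. Comparing $3$-ranks gives $2n\le104+2\dim E$. That is,
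$$\dim E\ge 8+|P|.$$

Each element of $E$ has an extension of $3$-power order, to whose dihedral quotient Proposition 3.3(1) applies. So the coloring satisfies (4) and (5). Also, two of the chosen meridians of $J_i$ have equal colors at one end exactly when they do at the other. Thus $c'=\pm c$ on $A_i$. A vector space is not the union of two proper subspaces, so the sign $\epsilon_i$ can be taken constant on $E$.

Given the signs, (4) leaves $10+|P|$ free parameters: the first entrance color of each of the ten lanes, and the $c_a$ for $a\in P$. Along a lane of $r_j$ the color is multiplied by $r_j(\epsilon_1,\epsilon_2)=\epsilon_j$. Conjugation by $u_j$ translates colors by a nonzero linear form $\lambda_j$ in the colors of its letters.

If $\epsilon_j=1$, then (5) imposes the single condition $\lambda_j=0$. If $\epsilon_j=-1$, it imposes five independent conditions. The conditions for the two relators involve disjoint variables. The dimension bound now forces $\epsilon_1=\epsilon_2=1$, and forces $E$ to be the entire solution space. That space contains $\chi_0$. ∎

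We now set up the equations. Given $v\in\mathcal V$, use $p_{j,\nu}$ as the first entrance vector of the active lane $\nu$ of $r_j$, and $u_j(p)\,p_{j,\nu}$ as its last exit vector. After imposing (4), there remain $40$ intermediate lane vectors and the $p'_a$ for $a\in P$. Denote these by $\mathbf q\in\mathbb S^D$. By (3), $u_j(p)$ fixes $e_0$, so (5) holds in every lane. Hence every pair $(v,\mathbf q)$ defines a representation of $\pi_K$.

By (3) there is also a distinguished choice $\mathbf q(v)$, for which $p'_a=G_ip_a$ for all active $a\in A_i$.

Take $\pi_K*F_m\to\Pi$ as in Section 2.4, and let
$$\mathcal Y=\mathbb S^D\times O(5)^m .$$
A pair $(v,y)\in\mathcal V\times\mathcal Y$ defines a representation $\rho_{v,y}$ of $\pi_K*F_m$. Let $f(v,y)$ be the list of matrices $\rho_{v,y}(w)-1$, where $w$ runs over a finite normal generating set of $\mathcal N$. This is an $\iota$-equivariant polynomial map over $k$. It vanishes exactly when $\rho_{v,y}$ descends to $\Pi$.

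**Lemma 4.2.** *Let $v=v_0(0)$ or $v_1(0)$. The real $\iota$-fixed zeros of $f(v,\cdot)$ are the points $y_\chi$ with $\rho_{v,y_\chi}=\rho_\chi\oplus1$, where $\chi$ is a character of $H_1(Y)$ extending $\chi_0$. Their number is odd. If $y_\chi$ is defined over an extension of $k$ of odd degree, then $\chi$ has $3$-power order.*

*Proof.* A fixed zero is a representation of $\Pi$ in $O(2)\times O(3)$. Its $O(3)$ part kills meridians, so it factors through the perfect group $\pi_1(X')$. It is therefore trivial by hypothesis. The coordinates of $\mathbf q$ are $\pm e_1$, and Lemma 4.1 shows that they all equal $e_1$. The extensions of $\chi_0$ form a nonempty coset in a group of odd order.

Suppose a prime $p\ge5$ divides the order of $\chi$. Then any field of definition of $y_\chi$ contains $\cos(2\pi/3p)$. This number generates an abelian extension of $\mathbb Q$ of degree $p-1$, unramified at $2$. Its degree over $k$ is $p-1$ if $p\ne5$, and $2$ if $p=5$. Both are even. ∎

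### 4.2 Analytic families

By a *family over $v_i$* we mean a real analytic arc $y(z)$ in $\mathcal Y$ such that $f(v_i(z^e),y(z))=0$ for some $e\ge1$, and $y(0)=y_\chi$ with $\chi$ of $3$-power order.

**Lemma 4.3.** *In a family, let $a,b\in P$, and suppose that $p'_a-p'_b=z^e\xi'+O(z^{e+1})$. Then $\xi'$ is a multiple of $\xi=\xi_a-\xi_b$.*

*Proof.* Let $\mathbb R^2$ be the span of $e_0$ and $e_1$, and let $\mathbf n\in\mathbb R^2$ be the normal of $R(e_1)$. Modulo $z^{e+1}$, the paired test curves $c=x_ax_b$ and $c'=x'_ax'_b$ map to
$$1+\sqrt3\,z^e\,\xi\wedge\mathbf n\qquad\text{and}\qquad 1+\sqrt3\,z^e\,\xi'\wedge\mathbf n .$$

The family maps $\Pi$ to the group of elements of $O(5,\mathbb R[z]/z^{e+1})$ with constant term in $O(2)$. Divide this group by the normal subgroup $1+z^e\,\xi\wedge\mathbb R^2$, and let $\Gamma$ be the image of $\Pi$. If $\xi'$ is not a multiple of $\xi$, then $c$ dies in $\Gamma$ and $c'$ survives.

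The elements of $\Gamma$ with constant term $1$ form a finitely generated torsion-free nilpotent group, with quotient the finite dihedral group $\rho_\chi(\Pi)$. Such a nilpotent group is residually a finite $3$-group [Gr]. It therefore has a characteristic subgroup of $3$-power index that misses $c'$. The quotient of $\Gamma$ by this subgroup contradicts Proposition 3.3(1). ∎

**Proposition 4.4.** *Every family over $v_0$ satisfies $\mathbf q=\mathbf q(v)$. No family over $v_1$ does.*

*Proof.* By Lemma 3.1(2), an element of $SO(3)$ that preserves the lines through all the $\xi_a-\xi_b$ is scalar, and hence trivial. A family over $v_1$ with $\mathbf q=\mathbf q(v)$ has $\xi'=G_1(0)\xi$ for all $a,b\in P$. Lemma 4.3 then gives $G_1(0)=1$, contrary to Lemma 3.1(3).

Now take a family over $v_0$. For $z$ near zero its representations are small, by Lemma 2.3 and openness. By Proposition 3.3(2) there are $H_i(z)\in O(e_0^\perp)$ with $p'_a=H_i(z)p_a$ for all active $a\in A_i$.

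Following a lane shows that $r_j(H)\,p_{j,\nu}=u_j(p)\,p_{j,\nu}$. For small $z\ne0$ the four vectors $p_{j,\nu}$ span $e_0^\perp$. Hence
$$r_j(H)=u_j(p)=r_j(G).$$

Let $\bar H$ be a limit point of $H(z)$ as $z\to0$. It fixes $e_1$ and satisfies the relators, so it is a representation of the perfect group $Q$ in $SO(3)$. The analytic function $p_a'-p_b'$ has the same norm as $p_a-p_b$, so it equals $z^e\bar H_1(\xi_a-\xi_b)+O(z^{e+1})$. Lemma 4.3 gives $\bar H_1=1$. The image of $\bar H$ is then cyclic and perfect, so $\bar H_2=1$.

Thus $H(z)\to(1,1)$. The map $(r_1,r_2)\colon O(4)^2\to O(4)^2$ is a local diffeomorphism at $(1,1)$, because the exponent matrix is invertible. So $H=G$ for small $z\ne0$. ∎

### 4.3 A square system

The equations $f=0$ are overdetermined. Definiteness allows us to replace them by as many equations as unknowns. At each fixed point of $\mathcal Y$, the tangent space is isomorphic as an $\iota$-module to
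$$T=T_+\oplus T_-,\qquad\dim T_+=4m,\quad\dim T_-=6m+3D .$$

**Proposition 4.5.** *There is an equivariant polynomial map $\Phi\colon\mathcal V\times\mathcal Y\to T$ over $k$, vanishing wherever $f$ does, with the following properties.*

1. *If a real analytic arc $(v(z),y(z))$ through $(v_0(0),y_\chi)$ satisfies $\Phi=0$, then it satisfies $f=0$.*
2. *The real zero set of $f(v_0(0),\cdot)$ has an invariant semialgebraic open neighborhood $U$ whose closure contains no other zeros of $\Phi(v_0(0),\cdot)$. The mod $2$ degree of $\Phi(v_0(0),\cdot)$ on $U$ over $0$ is one.*

*Proof.* Fix $\chi$. As a $\Pi$-module,
$$\mathfrak{so}(5)=\mathfrak{so}(2)\oplus\mathfrak{so}(3)\oplus(\mathbb R^2\otimes\mathbb R^3).$$
The first two summands are $\iota$-even and the third is $\iota$-odd. For $i=1,2$, the groups $\mathcal H^i$ are as follows.

* For the sign module $\mathfrak{so}(2)$ they are $H^i(Y,M;\mathbb R)$. So $\mathcal H^1=0$, and $\mathcal H^2$ is positive definite.
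* For the trivial module $\mathfrak{so}(3)$ they vanish, since $X'$ is a homology ball.
* For $\mathbb R^2$ their complexifications are $H^i(Y,M;\chi)$. These have dimensions $h_3$ and $h_2$, and the latter carries the twisted intersection form.

Lemma 2.1 and Proposition 3.2 give $I(Y,\chi)\le D$. By (2), the even part of $Z(\mathfrak{so}(5))$ therefore has a subspace of codimension at most $4m$ on which $o^2$ is positive definite. The odd part has such a subspace of codimension at most
$$6m-3h_3+3(h_2-b^+)\le6m+3D.$$

Evaluation on the normal generators embeds $Z(\mathfrak{so}(5))$ in the target of $f$. So there is an equivariant linear map $\Lambda_\chi$ from that target to $T$ such that
$$o\in Z(\mathfrak{so}(5)),\quad o\ne0,\quad\Lambda_\chi o=0\quad\Longrightarrow\quad o^2>0. \tag{6}$$
This is an open condition on $\Lambda_\chi$. By interpolation, choose an equivariant polynomial matrix $\Lambda(y)$ over $k$ that satisfies (6) at every $y_\chi$ and is otherwise generic. Put
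$$\Phi(v,y)=\Lambda(y)f(v,y).$$

Suppose $\Phi=0$ along an arc as in 1, but $f\ne0$. The leading coefficient $o$ of $f$ lies in $Z(\mathfrak{so}(5))$ and is killed by $\Lambda(y_\chi)$. Then $o^2>0$, contradicting Lemma 2.4. This proves 1.

Now fix $v=v_0(0)$. Where $f\ne0$ and $y$ is not fixed, varying $\Lambda$ moves $\Phi$ in all directions of $T$. Where $f\neq0$ and $y$ is fixed, it moves $\Phi$ in all directions of $T_+$. By a dimension count, a generic $\Lambda$ creates only finitely many zeros with $f\ne0$. So $U$ exists.

The fixed zeros in $U$ are the $y_\chi$. At each of them the even block of $d\Phi$ is invertible. Indeed, for an even tangent vector $\zeta$, the element $df(\zeta)$ maps to zero in $\mathcal H^2$. If $d\Phi(\zeta)=0$, then $df(\zeta)=0$ by (6), and so $\zeta=0$ by (2).

A small equivariant perturbation, vanishing on the fixed set, now makes all the zeros in $U$ nondegenerate. The zeros that are not fixed come in pairs. The number of fixed ones is odd by Lemma 4.2. ∎

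### 4.4 Completion of the proof

Let $\mathbf F=k(\mathcal V)$, and let $\mathbf F_0$ be the subfield fixed by $\iota$. Choose a nonzero $\iota$-odd coordinate function $\kappa$ on $\mathcal V$. Dividing the odd coordinates of $\mathcal Y$ and of $T$ by $\kappa$ turns all our equivariant equations into equations over $\mathbf F_0$.

Choose $\eta=(\eta_+,\kappa\eta_-)$, with $\eta_\pm$ generic vectors over $k$. For an indeterminate $\varepsilon$, the vector $\varepsilon\eta$ is a regular value of $\Phi$ on $\mathcal Y$ over $\mathbf F(\varepsilon)$. So
$$\Phi=\varepsilon\eta \tag{7}$$
has finitely many solutions in Puiseux series in $\varepsilon$ over $\overline{\mathbf F}$. Take the solutions with no pole at $\varepsilon=0$, and form the formal sum of their values there. This is a zero-cycle $\mathcal Z$ on $\{\Phi=0\}$, defined over $\mathbf F_0$. Let $\mathcal Z_0$ be the part of $\mathcal Z$ supported on
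$$\{f=0,\ \ \mathbf q=\mathbf q(v)\}.$$
We compute the parity of $\deg\mathcal Z_0$ twice. By Lemma 3.1(1), each arc $v_i$ embeds $\mathbf F$ in $k((s))$ and $\mathbf F_0$ in $L=k((s^2))$. After either base change, only closed points of odd degree over $L$ affect the parity.

*Points of odd degree.* Such a point has residue field $k'((\varpi))$, where $\varpi^e=cs^2$, $c\in k'$, and both $e$ and $[k':k]$ are odd. Embed $k'$ in $\mathbb R$ over $k$, and put $s=z^e$ and $\varpi=c^{1/e}z^2$. The point becomes a real Laurent series $y(z)$ with $y(-z)=\iota y(z)$.

This series has no pole, because $\mathcal Y(\mathbb R)$ is compact. It converges, because it is algebraic over convergent series. Its value $y(0)$ is $\iota$-fixed and defined over $k'$. So if $y(0)$ is a zero of $f(v_i(0),\cdot)$, Lemma 4.2 shows that $y(0)=y_\chi$ with $\chi$ of $3$-power order.

*The count over $v_1$.* A point of $\mathcal Z_0$ of odd degree would be a family over $v_1$ with $\mathbf q=\mathbf q(v)$. Proposition 4.4 excludes this. Hence $\deg\mathcal Z_0$ is even.

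*The count over $v_0$.* Let $\mathcal Z_1$ be the part of $\mathcal Z$ whose points have no pole at $s=0$ and specialize to complex zeros of $f(v_0(0),\cdot)$. It is defined over $L$.

Its degree counts those solutions of (7), in iterated complex Puiseux series, that specialize to a zero of $f(v_0(0),\cdot)$ as first $\varepsilon$ and then $s$ tend to zero. Complex conjugation pairs off the nonreal solutions. The real ones are exactly the solutions in $U$ over the real closed field of real Puiseux series with $0<\varepsilon\ll s\ll1$.

By Proposition 4.5(2), for real $v$ near $v_0(0)$ every sufficiently small regular value of $\Phi(v,\cdot)$ has an odd number of preimages in $U$. That number is uniformly bounded, so the statement transfers to this real closed field by the Tarski–Seidenberg principle. Hence $\deg\mathcal Z_1$ is odd.

Every point of $\mathcal Z_0$ of odd degree lies in $\mathcal Z_1$. Conversely, a point of $\mathcal Z_1$ of odd degree is an arc through some $y_\chi$, with $\chi$ of $3$-power order, on which $\Phi=0$. By Proposition 4.5(1) it is a family over $v_0$. By Proposition 4.4 it lies in $\mathcal Z_0$. Therefore
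$$\deg\mathcal Z_0\equiv\deg\mathcal Z_1\equiv1\pmod2 .$$
This contradicts the count over $v_1$, and proves Theorem 1.1. ∎

## 5 Further remarks

The hypothesis on $\pi_1(X')$ enters only in Lemma 4.2. In the homology ball $X$, the arc $v_1$ does lift, by sending $\gamma_i$ to $G_i$. Its limit contains the icosahedral representation, which is not solvable, so the argument of Lemma 4.3 does not apply.

Two questions remain. First, we obtain a gap of only one, and we do not know whether the gap can be arbitrarily large. Our proof needs both the signature bound and the bound in Lemma 4.1 to be sharp. Second, we do not decide whether a knot that bounds a *disk* in a homology ball must be slice.
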